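\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.}\ }{\hfill$\Box$\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}\ }

\title{Packing strongly connected spanning subgraphs\\ in tournaments and dense digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2004 Bang-Jensen and Yeo conjectured that every $k$-edge-connected tournament can be decomposed into $k$ strongly connected spanning subgraphs. For regular tournaments this is Kelly's conjecture on Hamilton decompositions. We prove the conjecture of Bang-Jensen and Yeo for all sufficiently large tournaments and all $k$. We also show that every large robust outexpander of linear minimum semi-degree $\delta$ decomposes into $\delta$ strongly connected spanning subgraphs. This extends the Hamilton decomposition theorem of K\"uhn and Osthus to irregular digraphs, and applies to all large oriented graphs of semi-degree at least $cn$ with $c>3/8$.
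\end{abstract}

\section{Introduction}

A digraph is \emph{strongly connected}, or \emph{strong}, if it contains a directed path from each vertex to each other vertex. A strong digraph on $n\ge2$ vertices has at least $n$ edges, and equality holds exactly when it is a directed Hamilton cycle. Finding many edge-disjoint Hamilton cycles in a digraph is a classical problem. Its best known instance is Kelly's conjecture from 1968, which states that every regular tournament decomposes into Hamilton cycles. K\"uhn and Osthus \cite{KO} proved this for all large tournaments.

Without regularity, Hamilton cycles no longer match the natural upper bounds. Call a digraph \emph{$k$-edge-connected} if at least $k$ edges leave every nonempty proper set of vertices. K\"uhn, Lapinskas, Osthus and Patel \cite{KLOP} constructed tournaments whose connectivity has order $k^2$ and which do not contain $k$ edge-disjoint Hamilton cycles. (Pokrovskiy \cite{Pok} showed that vertex connectivity of this order suffices.) Bang-Jensen and Yeo \cite{BJY} proposed that nothing is lost if one packs strong spanning subgraphs instead.

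\begin{conjecture}\label{conj}
Every $k$-edge-connected tournament can be decomposed into $k$ strong spanning subgraphs.
\end{conjecture}

The condition is necessary, since each subgraph needs an edge in every cut. A regular tournament on $2k+1$ vertices is $k$-edge-connected and has $k(2k+1)$ edges, so in this case all the subgraphs must be Hamilton cycles. Thus Conjecture \ref{conj} contains Kelly's conjecture; see also the survey \cite{KOs}. Bang-Jensen and Yeo proved it in three cases: when $k=2$, when some cut with at least two vertices on each side has exactly $k$ edges, and when all in- and outdegrees are at least $37k$. To our knowledge, these results and the regular case were the main progress on the problem. Our main result settles it for all large tournaments.

\begin{theorem}\label{main}
There exists $n_0$ such that for every $k\ge 1$, every $k$-edge-connected tournament on at least $n_0$ vertices can be decomposed into $k$ strong spanning subgraphs.
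\end{theorem}

Hence in a large tournament the maximum number of edge-disjoint strong spanning subgraphs equals the edge-connectivity. A strong digraph contains a spanning in-branching and a spanning out-branching with any given root, so we also obtain the following. It was proved in \cite{BJY} with $74k$ in place of $2k$.

\begin{corollary}
Every $2k$-edge-connected tournament on at least $n_0$ vertices contains $k$ spanning in-branchings and $k$ spanning out-branchings with arbitrarily prescribed roots, all pairwise edge-disjoint.
\end{corollary}

We next consider dense digraphs. Ferber, Krivelevich and Sudakov \cite{FKS} asked how many edge-disjoint Hamilton cycles an oriented graph must contain, as a function of its minimum semi-degree $\delta^0\ge 3n/8$. The degree of a largest regular spanning subgraph is an upper bound, and Ferber, Long and Sudakov \cite{FLS} showed that it is asymptotically attained when $\delta^0\ge cn$ with $c>3/8$. For strong spanning subgraphs we show that the answer is exactly $\delta^0$, in a more general setting.

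For a set $S$ of vertices in an $n$-vertex digraph $G$, let $RN^+_\nu(S)$ be the set of vertices with at least $\nu n$ inneighbors in $S$. Following \cite{KOT}, we call $G$ a \emph{robust $(\nu,\tau)$-outexpander} if $|RN^+_\nu(S)|\ge|S|+\nu n$ whenever $\tau n\le|S|\le(1-\tau)n$.

\begin{theorem}\label{robust}
For every $\alpha>0$ there exists $\tau>0$ such that for every $\nu>0$ and every sufficiently large $n$ the following holds. Suppose that:
\begin{enumerate}[(i)]
\item $G$ is a digraph on $n$ vertices with $\delta^0(G)\ge\alpha n$, and
\item $G$ is a robust $(\nu,\tau)$-outexpander.
\end{enumerate}
Then $G$ can be decomposed into $\delta^0(G)$ strong spanning subgraphs.
\end{theorem}

For regular $G$ this is the main theorem of \cite{KO}, which we use as a black box. Oriented graphs of semi-degree at least $cn$, $c>3/8$, are robust outexpanders \cite[Lemma 13.1]{KO}, which gives the next statement.

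\begin{corollary}
Let $c>3/8$ and let $n$ be sufficiently large. Every oriented graph $G$ on $n$ vertices with $\delta^0(G)\ge cn$ can be decomposed into $\delta^0(G)$ strong spanning subgraphs.
\end{corollary}

When $k$ is small compared with $n$, our argument works for all \emph{semicomplete} digraphs, in which every two vertices are joined in at least one direction.

\begin{theorem}\label{sparse}
There exists $C$ such that every $k$-edge-connected semicomplete digraph on at least $Ck$ vertices can be decomposed into $k$ strong spanning subgraphs.
\end{theorem}

The proof of Theorem \ref{robust} starts from the scheme of \cite{FKS}: reserve a sparse expanding subgraph, split the rest into nearly spanning structures, and complete each of them using the reserve. We arrange that what remains of the reserve is exactly regular, although $G$ is not. For Theorem \ref{sparse} we redirect edges until Schrijver's bibranching theorem gives strong connectivity. These two results leave the highly connected tournaments that have a sparse cut. There we build a small strong core in each subgraph and finish with Edmonds' branching theorem.

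\medskip\noindent{\bf Definitions and notation:}\, Digraphs have no loops or parallel edges unless we call them multigraphs. Paths and cycles are directed, and $x$ \emph{reaches} $y$ if there is a path, possibly trivial, from $x$ to $y$. We write $\delta^+,\delta^-$ for the minimum out- and indegree, $\delta^0=\min\{\delta^+,\delta^-\}$, and $e(S,R)$ for the number of edges with tail in $S$ and head in $R$. The \emph{degree} of a vertex in a set of edges counts both directions.

We often describe a packing as a partial coloring of the edges. Uncolored edges can be added to any class at the end, so packing and decomposing are equivalent. Constants in a hierarchy $a\ll b\ll c$ are chosen from right to left, each sufficiently small in terms of those to its right. An event holds \emph{w.h.p.} if its probability tends to $1$ as $n\to\infty$.

\section{Tools}

\subsection{Probabilistic tools}

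Besides Chebyshev's inequality we use only the following bound \cite{Hoe}.

\begin{lemma}\label{hoeffding}
Let $X$ be a sum of independent random variables taking values in intervals of lengths $c_1,\dots,c_m$. Then $\Pr(|X-\mathbb EX|\ge t)\le2\exp(-2t^2/\sum c_i^2)$. The same bound, with all $c_i=1$, holds for a hypergeometric variable with $m$ draws.
\end{lemma}

\subsection{Branchings and edge colorings}

We need Edmonds' branching theorem \cite{Ed}, a special case of Schrijver's bibranching theorem \cite{Sch}, and a theorem of de Werra \cite{dW}. The first two can also be found in \cite[Chapters 53 and 54]{Sbook}.

\begin{theorem}\label{edmonds}
Let $R_1,\dots,R_k$ be sets of vertices in a digraph with vertex set $V$. Suppose that $e(S,V\setminus S)\ge|\{j:R_j\cap S=\emptyset\}|$ for every nonempty $S\subseteq V$. Then there are edge-disjoint subgraphs $F_1,\dots,F_k$ such that every vertex reaches $R_j$ in $F_j$.
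\end{theorem}

\begin{theorem}\label{schrijver}
Let the vertices of a $k$-edge-connected directed multigraph be partitioned into nonempty sets $A$ and $B$. Then there are $k$ edge-disjoint subgraphs, in each of which every vertex of $A$ reaches $B$ and every vertex of $B$ is reached from $A$.
\end{theorem}

\begin{theorem}\label{dewerra}
For every $k$, the edges of a bipartite multigraph can be $k$-colored so that the numbers of edges of any two colors differ by at most one, both in total and at each vertex.
\end{theorem}

\subsection{Robust expanders}

We quote three results. The first is from \cite{KOT}, and the others are Theorem 1.2 and Lemma 5.2 of \cite{KO}.

\begin{theorem}\label{KOT}
Let $1/n\ll\nu\le\tau\ll\alpha$. Every robust $(\nu,\tau)$-outexpander on $n$ vertices with minimum semi-degree at least $\alpha n$ has a Hamilton cycle.
\end{theorem}

\begin{theorem}\label{KO}
Let $1/n\ll\nu\le\tau\ll\alpha$. Every $r$-regular robust $(\nu,\tau)$-outexpander on $n$ vertices with $r\ge\alpha n$ decomposes into Hamilton cycles.
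\end{theorem}

\begin{lemma}\label{degrees}
Let $1/n\ll\eps\ll\nu\le\tau\ll\alpha$ and $1/n\ll\xi\le\nu^2/3$. Let $G$ be a robust $(\nu,\tau)$-outexpander on $n$ vertices with $\delta^0(G)\ge\alpha n$. Let $n_x^+,n_x^-$ be integers between $(1-\eps)\xi n$ and $(1+\eps)\xi n$ with $\sum_xn_x^+=\sum_xn_x^-$. Then $G$ has a spanning subgraph in which each $x$ has outdegree $n_x^+$ and indegree $n_x^-$.
\end{lemma}

The next fact is immediate from the definition.

\begin{fact}\label{stable}
Let $1/n\ll\nu\le\tau\le1/4$ and let $G$ be a robust $(\nu,\tau)$-outexpander on $n$ vertices. Deleting a set of edges of maximum degree at most $\nu n/2$ leaves a robust $(\nu/2,\tau)$-outexpander. Deleting at most $\nu n/4$ vertices, and then adding at most one vertex, gives a robust $(\nu/2,2\tau)$-outexpander.
\end{fact}

The three lemmas below are of a standard kind (compare \cite{FKS,GGKO,KO}). We include proofs of the versions we need.

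\begin{lemma}\label{reserve}
Let $1/n\ll\nu_1\ll\tau_1\ll\xi\ll\nu\le\tau\ll\alpha$. Every robust $(\nu,\tau)$-outexpander $G$ on $n$ vertices with $\delta^0(G)\ge\alpha n$ has a spanning $\lfloor\xi n\rfloor$-regular subgraph which is a robust $(\nu_1,\tau_1)$-outexpander.
\end{lemma}

\begin{proof}
Put $\nu_0=\alpha\tau_1/2$. If $\tau_1n\le|S|<\tau n$, then counting the edges with tail in $S$ gives $|RN^+_{\nu_0}(S)|\ge\alpha n/2$. If $|S|>(1-\tau)n$, then $RN^+_{\nu_0}(S)=V(G)$. So $G$ is a robust $(\nu_0,\tau_1)$-outexpander.

Form $G_1$ by keeping each edge independently with probability $\xi^2/4$. For fixed $S$, each vertex of $RN^+_{\nu_0}(S)$ keeps fewer than $\nu_1n$ inneighbors in $S$ with probability $e^{-\Omega(n)}$, and these events are independent. The probability that $\nu_0n/2$ of them occur is $e^{-\Omega(n^2)}$. By a union bound over $S$, w.h.p.\ $G_1$ is a robust $(\nu_1,\tau_1)$-outexpander. Also, w.h.p.\ all its in- and outdegrees are at most $\xi^2n/2$. Apply Lemma \ref{degrees} to $G-E(G_1)$ with $\eps=\xi$ and $n_x^\pm=\lfloor\xi n\rfloor-d^\pm_{G_1}(x)$, and add $G_1$ to the result.
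\end{proof}

\begin{lemma}\label{sample}
Let $\nu'\ll\nu\le\tau\le1/4$, and let $\eta>0$ and $p$ be any constants. Suppose that:
\begin{enumerate}[(i)]
\item $H$ is a robust $(\nu,\tau)$-outexpander on $n$ vertices, partitioned into blocks of size at most $p$, and
\item $U$ is the union of a random family of blocks, each taken independently with probability $\eta$.
\end{enumerate}
Then $H[U]$ is a robust $(\nu',2\tau)$-outexpander with probability $1-o(1/n)$.
\end{lemma}

\begin{proof}
Put $\theta=\nu'/\tau$ and $q=\lceil\ln^2n\rceil$. For a sequence $Q$ of $q$ vertices, let $R_Q$ be the set of vertices that have at most $\theta q$ inneighbors among the terms of $Q$. Let $S_Q$ be the set of vertices with at most $\sqrt\theta n$ outneighbors in $R_Q$. There are only $n^q$ sequences. So by Lemma \ref{hoeffding}, with probability $1-o(1/n)$ each of the sets $R_Q,S_Q$ occupies the same proportion of $U$ as of $V(H)$, up to $o(1)$. Assume this.

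Suppose that $S\subseteq U$ violates the expansion condition, and put $\sigma=|S|/|U|\in[2\tau,1-2\tau]$. Then there is a set $R\subseteq U$ of size at least $(1-\sigma-\nu')|U|$ whose vertices each have at most $\theta|S|/2$ inneighbors in $S$. Sampling from $S$ at random gives a sequence $Q$ in which, for every vertex of $H$, the proportion of its inneighbors is within $\theta/2$ of the proportion in $S$. Then $R\subseteq R_Q$ and $e(S,R_Q)\le2\theta|S|n$, so $|S\setminus S_Q|\le2\sqrt\theta|S|$. It follows that $|R_Q|\ge(1-\sigma-2\nu')n$, and that $S_Q$ has a subset $S'$ of size $\lfloor(\sigma-3\sqrt\theta)n\rfloor$. By the expansion of $H$, at least $\nu n/2$ vertices of $R_Q$ lie in $RN^+_\nu(S')$. Thus $e(S',R_Q)\ge\nu^2n^2/2>\sqrt\theta n^2$, contrary to the definition of $S_Q$.
\end{proof}

\begin{lemma}\label{link}
Let $U$ be a set of vertices in a digraph $H$, and let $1/|U|\ll\beta\ll\nu\le\tau\ll\xi$. Suppose that:
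\begin{enumerate}[(i)]
\item $H[U]$ is a robust $(\nu,\tau)$-outexpander,
\item every vertex of $H$ has at least $\xi|U|$ outneighbors and at least $\xi|U|$ inneighbors in $U$, and
\item $y_1,\dots,y_t$ and $x_1,\dots,x_t$ are two lists of distinct vertices outside $U$, with $1\le t\le\beta|U|$.
\end{enumerate}
Then there are paths from $y_i$ to $x_i$ (cycles if $y_i=x_i$), $1\le i\le t$, whose interiors are nonempty and partition $U$.
\end{lemma}

\begin{proof}
We choose the first $t-1$ paths in turn, each with at most $3/\nu$ inner vertices. By Fact \ref{stable}, the unused part $U'$ of $U$ always spans a robust $(\nu/2,2\tau)$-outexpander. So the set of vertices within a given distance of $N^+(y_i)\cap U'$ in $H[U']$ grows by $\nu|U'|/2$ in each step, until it has more than $(1-2\tau)|U'|$ elements. It then meets $N^-(x_i)$, which gives the path. For the last path, add to $H[U']$ a vertex with the outneighbors of $y_t$ and the inneighbors of $x_t$, and apply Theorem \ref{KOT}.
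\end{proof}

\subsection{Short paths in semicomplete digraphs}

The \emph{score} of a vertex $v$ is $d^+(v)-d^-(v)$. We list the vertices of a semicomplete digraph in nondecreasing order of score. A path \emph{avoids} $(F,E_0)$ if it has no inner vertex in $F$ and no edge in $E_0$.

\begin{lemma}\label{forward}
Let $1/n\ll\beta\ll\theta$. Suppose that:
\begin{enumerate}[(i)]
\item $T$ is a semicomplete digraph on $n$ vertices in which $x$ is listed at least $\theta n$ places after $y$, and
\item $F$ is a set of at most $\beta n$ vertices and $E_0$ is a set of edges of maximum degree at most $\beta n$.
\end{enumerate}
Then some path of length $3$ from $x$ to $y$ avoids $(F,E_0)$.
\end{lemma}

\begin{proof}
Let $S=N^+(x)$ and $R=N^-(y)$. Fewer than $10\beta n^2$ edges from $S$ to $R$ fail to give such a path. So assume that $e(S,R)<10\beta n^2$, and put $\delta=\sqrt\beta$. As $T$ is semicomplete, $|S\cap R|\le5\delta n$.

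We have $d^+(x)+d^-(y)\ge d^-(x)+d^+(y)$, and these four degrees sum to at least $2n-2$. So $|S|+|R|\ge n-1$. Hence at most $5\delta n+1$ vertices lie outside $S\cup R$, and $e(S,V\setminus S)\le6\delta n^2$.

Put $\sigma=2|S|-n$. The score of $x$ is at most $\sigma+1$, and that of $y$ is at least $n-1-2|R|\ge\sigma-11\delta n$. Let $Z$ be the set of vertices listed from $y$ to $x$. All their scores are within $11\delta n$ of $\sigma$. The total score of a set is the number of edges leaving it minus the number entering it. For $Z_1=Z\cap S$ this total is at most
\[
|Z_1|(|S|-|Z_1|)-|Z_1|(n-|S|)+12\delta n^2=\sigma|Z_1|-|Z_1|^2+12\delta n^2 .
\]
Similarly, for $Z_2=Z\setminus S$ it is at least $\sigma|Z_2|+|Z_2|^2-12\delta n^2$. Therefore $|Z_1|^2,|Z_2|^2\le23\delta n^2$, which contradicts $|Z|\ge\theta n$.
\end{proof}

\begin{lemma}\label{targets}
Let $1/n\ll\beta\ll\eps$, and let $T$ be a tournament on at most $n$ vertices with $\delta^+(T)\ge d\ge\eps n$. Then there is a set $A_0$ of at least $1.3d$ vertices with the following property. For all distinct $v\in V(T)$ and $w\in A_0$, every set $F$ of at most $\beta n$ vertices, and every set $E_0$ of edges of maximum degree at most $\beta n$, some path of length at most $5$ from $v$ to $w$ avoids $(F,E_0)$.
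\end{lemma}

\begin{proof}
Let $A_0$ consist of the first $\lceil1.3d\rceil$ vertices in the list. Use only edges outside $E_0$ whose heads are outside $F$. Take a set $N$ of $\lceil0.99d\rceil$ outneighbors of $v$. Some vertex of $N$ has at most $(|N|-1)/2$ outneighbors in $N$, so it reaches at least $0.49d$ further vertices in one step. Hence $v$ reaches at least $1.48d$ vertices within two steps. One of them is listed at least $0.1d$ places after $w$, and Lemma \ref{forward} joins it to $w$. The resulting walk contains the required path.
\end{proof}

\section{Packing in robust expanders}

This section proves Theorem \ref{robust}. We may assume that $\nu\le\tau$. Choose constants
\[
1/n\ll1/p\ll\eta\ll\beta\ll\nu_2\ll\nu_1\ll\tau_1\ll\xi\ll\nu\le\tau\ll\alpha
\]
with $p$ prime. Let $V=V(G)$ and $k=\delta^0(G)$. Let $H$ be the $h$-regular subgraph given by Lemma \ref{reserve}, where $h=\lfloor\xi n\rfloor$, and put $r=k-h$.

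Every vertex \emph{claims} $r$ of its out-edges and $r$ of its in-edges in $G-E(H)$. We call these its \emph{tail claims} and \emph{head claims}. An edge may be claimed by one or both of its ends, and unclaimed edges of $G-E(H)$ are ignored. The number of edges claimed only by their tail equals the number claimed only by their head.

A \emph{unit} is either one edge claimed by both ends, or a pair consisting of an edge claimed only by its tail and an edge claimed only by its head. So a unit carries one tail claim, of a vertex $x$, and one head claim, of a vertex $z$. We call $xz$ its \emph{virtual edge}. A \emph{piece} is a set $P$ of units in which no vertex has two tail claims or two head claims, and in which neither the tail-claimed edges nor the head-claimed edges contain a cycle.

Let $Y(P)$ be the set of vertices with no tail claim in $P$, and let $X(P)$ be the set with no head claim. These sets have the same size. A \emph{completion} of $P$ is a set of edges of $H$ which forms a strong spanning subgraph together with the edges of $P$, and in which each vertex of $Y(P)$ has outdegree one, each vertex of $X(P)$ has indegree one, and all other in- and outdegrees are zero.

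The pairing used in the next proof is that of Eswaran and Tarjan \cite{ET}.

\begin{lemma}\label{complete}
Let $P$ be a piece and let $H'$ be a spanning subgraph of $H$. Suppose that:
\begin{enumerate}[(i)]
\item $U\subseteq X(P)\cap Y(P)$, $|U|\ge\eta n/2$ and $|Y(P)\setminus U|\le\beta|U|$,
\item $H'[U]$ is a robust $(\nu_2,2\tau_1)$-outexpander, and
\item in $H'$ every vertex has at least $\xi|U|/3$ outneighbors and at least $\xi|U|/3$ inneighbors in $U$.
\end{enumerate}
Then $P$ has a completion in $H'$.
\end{lemma}

\begin{proof}
In $P$, every vertex reaches $Y(P)$ along tail-claimed edges and is reached from $X(P)$ along head-claimed edges. Fix such a path from each vertex of $X(P)\setminus U$, and such a path to each vertex of $Y(P)\setminus U$. Remove from $U$ all ends of these paths and one more vertex, and call the rest $U'$. Put $X'=X(P)\setminus U'$ and $Y'=Y(P)\setminus U'$. Then $1\le|X'|=|Y'|\le4\beta|U'|$. Every vertex of $X'$ reaches $Y'$ in $P$, and every vertex of $Y'$ is reached from $X'$.

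Take a maximal family of pairs $(x_1,y_1),\dots,(x_m,y_m)$ in $X'\times Y'$, with distinct $x_i$ and distinct $y_i$, such that $x_i$ reaches $y_i$ in $P$. Match $y_i$ with $x_{i+1}$, indices modulo $m$, and match the rest of $Y'$ with the rest of $X'$ arbitrarily. By Fact \ref{stable} and Lemma \ref{link}, we can join each vertex of $Y'$ to its partner by a path in $H'$ so that the interiors partition $U'$. These paths have the required degrees.

All the $x_i$ and $y_i$ now lie in one strong component. By maximality, every other vertex of $X'$ reaches some $y_i$, and every other vertex of $Y'$ is reached from some $x_i$. So the component contains all the new paths, and hence $X(P)\cup Y(P)$. Therefore it contains every vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{robust}]
We partition the claimed edges into pieces and give them edge-disjoint completions.

\step{Step 1: matchings of units.}
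Following an idea of Alon \cite{Alon}, give the vertices independent uniform labels in $\mathbb Z_p$. The \emph{difference} of an edge is the label of its head minus that of its tail. By Lemma \ref{hoeffding}, w.h.p.\ each label is used at most $2n/p$ times, and each vertex has $r/p+o(n)$ tail claims and $r/p+o(n)$ head claims of each difference.

Let $t$ be the number of edges claimed only by their tail. If $t\le\sqrt n$, set aside all singly claimed edges. Suppose that $t>\sqrt n$. The differences of two edges are independent unless the edges have the same pair of ends. So by Chebyshev's inequality, w.h.p.\ each difference has $(1+o(1))t/p$ singly claimed edges of each of the two kinds. For each difference, set aside a random subset of the more numerous kind to make the two numbers equal. By Lemma \ref{hoeffding}, w.h.p.\ this affects $o(n)$ edges at each vertex. Fix a successful outcome, and group the remaining claimed edges into units, pairing only edges of equal difference.

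For each $j\ne0$, the virtual edges of the units of difference $j$ form a bipartite multigraph between tails and heads, with all degrees $r/p+o(n)$. By K\"onig's theorem it splits into $r/p+o(n)$ matchings. Each vertex is missed, on each side, by $o(n)$ of all these matchings. So only $o(n)$ matchings miss more than $n/p$ vertices on a side, and we set these aside. The number $N_1$ of remaining matchings satisfies $r-2n/p\le N_1\le r$.

\step{Step 2: large pieces.}
Consider one of these matchings $M$, of difference $j$. Its virtual edges form disjoint paths and cycles on $V$, possibly loops. Cutting the long ones into segments, we partition $V$ into blocks of size at most $p$ so that at most $2n/p$ virtual edges join different blocks. Choose a uniform $s\in\mathbb Z_p$, and let $U$ be the union of a random family of blocks, each taken independently with probability $\eta$. Delete from $M$
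\begin{itemize}
\item every unit containing an edge whose tail has label $s$, and
\item every unit whose virtual edge meets $U$.
\end{itemize}
A cycle of edges of difference $j$ visits every label, so what remains is a piece $P$. We have $U\subseteq X(P)\cap Y(P)$. The first rule deletes at most $4n/p$ units, since each of them has a tail claim at label $s$ or a head claim at label $s+j$. Hence $|Y(P)\setminus U|\le7n/p$.

Each unit is deleted with probability at most $3\eta$, and the choices for different matchings are independent. So w.h.p.\ every vertex lies in $Y(P)$ for at most $4\eta n$ of these pieces, and likewise for $X(P)$.

We complete the pieces one after another, revealing the random choices for each only when it is treated. Let $H'$ be $H$ without the completions found so far. As long as the bound $4\eta n$ has not been violated, $H'$ is a robust $(\nu_1/2,\tau_1)$-outexpander with $\delta^0(H')\ge\xi n/2$. The current set $U$ is independent of $H'$. By Lemmas \ref{hoeffding} and \ref{sample}, the hypotheses of Lemma \ref{complete} hold with probability $1-o(1/n)$. Thus w.h.p.\ all $N_1$ pieces receive edge-disjoint completions. Fix such an outcome.

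\step{Step 3: small pieces.}
Every vertex now has at most $5\eta n$ unused claims of each type. The two kinds of unused singly claimed edges are equally numerous, so we can group all unused claimed edges into at most $5\eta n^2$ units. Say that one unit \emph{points to} another if an end of one of its edges has a claim in the other. Each unit points to at most $40\eta n$ others. So the units can be divided into at most $80\eta n+1$ classes with no pointing inside a class. Subdividing the classes, we obtain $N_2\le\sqrt\eta n$ sets of at most $\beta n/4$ units each. Every such set is a piece.

Complete these pieces in turn by Lemma \ref{complete}, taking $U$ to be the set of vertices with no claim in the piece. This set omits at most $\beta n/2$ vertices, and all earlier completions together have maximum degree at most $3\sqrt\eta n$. So the hypotheses follow from Fact \ref{stable}.

\step{Step 4: the rest of $H$.}
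Put $N=N_1+N_2$. Every claim lies in exactly one piece. Hence every vertex belongs to $Y(P)$ for exactly $N-r$ pieces, and to $X(P)$ for exactly $N-r$ pieces. The completions therefore form an $(N-r)$-regular subgraph of $H$, where $N-r\le\sqrt\eta n$. The rest of $H$ is a regular robust $(\nu_1/2,\tau_1)$-outexpander of degree $h-N+r\ge\xi n/2$. By Theorem \ref{KO} it decomposes into Hamilton cycles. Altogether we have $N+(h-N+r)=k$ edge-disjoint strong spanning subgraphs.
\end{proof}

\section{Packing in digraphs of small connectivity}

\begin{proof}[Proof of Theorem \ref{sparse}]
Let $T$ be the digraph, and let $n\ge Ck$ be its order. Let $\beta$ be given by Lemma \ref{forward} with $\theta=1/200$, and choose $1/C\ll1/s\ll\beta$ with $s$ an integer. Cut the list of vertices into consecutive intervals $V_1,\dots,V_{100}$ of nearly equal size. The vertices of $V_i$ have \emph{level} $i$.

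\step{Step 1: reserving downward paths.}
Call an edge $xy$ \emph{safe} if there are at least $\beta n/10$ paths of length $2$ from $x$ to $y$. If $xy$ is unsafe, then $y$ has indegree less than $\beta n/10$ in $T[N^+(x)]$. As this digraph is semicomplete, $x$ has at most $\beta n/5+1$ unsafe out-edges. The same holds for in-edges, so the unsafe edges have maximum degree at most $\beta n/2$.

We color a set $E_0$ of safe edges, of maximum degree at most $\beta n/40$, so that
\begin{itemize}
\item[$(*)$] in each of the $k$ colors, $x$ reaches $y$ whenever the level of $x$ exceeds that of $y$ by at least $6$.
\end{itemize}
Choose pairwise disjoint sets $Z_{ij}\subseteq V_i$ of size $s$, for $i\le100$ and $j\le k$. In color $j$ we request a path
\begin{itemize}
\item from each vertex of $V_{i+2}$ to some vertex of $Z_{ij}$,
\item to each vertex of $V_i$ from some vertex of $Z_{i+2,j}$, and
\item from each vertex of $Z_{i'j}$ to each vertex of $Z_{ij}$, whenever $i'\ge i+2$.
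\end{itemize}
In the first two items the requests are spread evenly over the $s$ available vertices. These paths imply $(*)$. There are at most $3kn$ requests, and each vertex is an end of at most $2k+2n/s+100s\le\beta n/100$ of them.

Serve the requests one at a time by Lemma \ref{forward}. Avoid unsafe and colored edges, and avoid inner vertices that already meet $\beta n/100$ colored edges. There are at most $1800k/\beta\le\beta n$ such vertices, and the degree bound is maintained.

For each $xy\in E_0$, at least $\beta n/20\ge k$ paths of length $2$ from $x$ to $y$ survive in $T-E_0$. Hence $T-E_0$ is still $k$-edge-connected.

\step{Step 2: redirecting edges.}
Form a multigraph $D$ from $T-E_0$ by adding $k+1$ \emph{artificial} edges from $x$ to $y$ for every pair as in $(*)$. Let $A=V_1\cup\dots\cup V_{50}$, let $B$ be its complement, and fix $a\in V_{30}$ and $b\in V_{71}$. We allow two moves on an edge $uv$ from $A$ to $B$:
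\begin{itemize}
\item if $v$ has level at most $56$, replace $uv$ by $ua$ (or delete it if $u=a$);
\item if $u$ has level at least $45$, replace $uv$ by $bv$ (or delete it if $v=b$).
\end{itemize}
Perform moves as long as this can be done while keeping $D$ $k$-edge-connected. Every move reduces the number of edges from $A$ to $B$, so the process stops.

Any $k$ edge-disjoint subgraphs $F_1,\dots,F_k$ of $D$ give a coloring of $T-E_0$: for each non-artificial edge of $F_j$, give color $j$ to the edge of $T$ from which it came. By $(*)$, if $x$ reaches $y$ in $F_j$, then $x$ reaches $y$ in color $j$ in $T$. We distinguish two cases.

\step{Case I:} \emph{No edge admits a move.} Then every edge from $A$ to $B$ goes from level at most $44$ to level at least $57$. Apply Theorem \ref{schrijver} to $(A,B)$, and fix a color and a vertex $c\in V_{50}$. Every vertex of $A$ reaches the head of an edge of $D$ from $A$ to $B$, and so reaches $c$ by $(*)$. Every vertex of $B$ reaches $V_1\subseteq A$, and so reaches $c$ as well. In the same way $c$ reaches the tails of all edges of $D$ from $A$ to $B$, hence all of $B$, and then all of $A$ from $V_{100}$. So each color is strong and spanning.

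\step{Case II:} \emph{Some edge $uv$ admits a move, but the move would destroy $k$-edge-connectivity.} Then exactly $k$ edges leave some set $S$, and $uv$ is one of them while its replacement is not. For the first move this gives $a\in S$ and $v\notin S$. For the second it gives $u\in S$ and $b\notin S$. No artificial edge leaves $S$, so in both cases
\[
V_1\cup\dots\cup V_{24}\subseteq S\subseteq V_1\cup\dots\cup V_{76}.
\]
Apply Theorem \ref{schrijver} to $S$ and its complement. Each $F_j$ contains exactly one edge $u_jv_j$ leaving $S$. So in color $j$ all of $S$ reaches $u_j$, and $v_j$ reaches all vertices outside $S$. By $(*)$, every vertex outside $S$ reaches $V_1\subseteq S$, and every vertex of $S$ is reached from $V_{100}$. Hence every vertex reaches $u_j$ and is reached from $v_j$. As $u_j$ reaches $v_j$, color $j$ is strong and spanning.
\end{proof}

\section{Packing in tournaments}

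It remains to treat highly connected tournaments with a sparse cut.

\begin{proposition}\label{cut}
Let $1/n\ll\gamma\ll\eps$. Suppose that:
\begin{enumerate}[(i)]
\item $T$ is a $k$-edge-connected tournament on $n$ vertices with $k\ge\eps n$, and
\item $V(T)$ has a partition into sets $A',B'$ of size at least $\eps n$ with $e(A',B')\le\gamma n^2$.
\end{enumerate}
Then $T$ can be decomposed into $k$ strong spanning subgraphs.
\end{proposition}

\begin{proof}
Choose $\gamma\ll\gamma_1\ll\gamma_2\ll\gamma_3\ll\beta\ll\eps$, and write $\delta^\pm=\delta^\pm(T)\ge k$. Since $\delta^+|A'|\le|A'|^2/2+\gamma n^2$, we have $|A'|\ge1.99\delta^+$. Similarly $|B'|\ge1.99\delta^-$. Hence the nonempty sets
\[
L^+=\{v:d^+(v)\le1.1\delta^+\},\qquad L^-=\{v:d^-(v)\le1.1\delta^-\}
\]
are disjoint. These are the vertices that may have no out-edges, respectively in-edges, to spare. Call an edge \emph{shared} if it goes from $L^+$ to $L^-$.

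In Steps 1--6 we build a strong subgraph in each color, containing all atypical vertices. In Step 7 we extend these subgraphs to span $T$.

\step{Step 1: paths from $L^+$ to $L^-$.}
If there are at least $k$ shared edges, color all of them using Theorem \ref{dewerra}, and let $P_j$ be one edge of color $j$.

Otherwise, by Menger's theorem, take $k$ edge-disjoint paths $P_1,\dots,P_k$ from $L^+$ to $L^-$ of minimum total length, and give $P_j$ color $j$. By minimality no inner vertex lies in $L^+\cup L^-$, every shared edge is one of the paths, and the union of the paths is acyclic. This union has at most $2n^{3/2}$ edges, by an argument from \cite{KL}. Indeed, in a topological order the distances between the ends of its edges sum to at most $kn\le n^2$. So at most $n^{3/2}$ edges have distance at least $\sqrt n$, and at most $n^{3/2}$ have smaller distance.

In both cases all shared edges are colored. At each vertex of $L^+$ the colored out-edges either have distinct colors or include all $k$ colors, and likewise for the in-edges at $L^-$.

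\medskip
Let $X$ be the set of vertices incident with at least $\gamma_1n$ edges that go from $A'$ to $B'$ or lie on some $P_j$. Then $|X|\le\gamma_1n$. Put $A=A'\setminus X$ and $B=B'\setminus X$. Each vertex of $A$ has at most $2\gamma_1n$ outneighbors outside $A$, and at least $1.9\delta^-$ inneighbors in $B$. The symmetric statements hold for $B$. In particular,
\[
L^+\subseteq A\cup X\quad\text{and}\quad L^-\subseteq B\cup X .
\]
So there are at most $3\gamma_1n^2$ shared edges, and at most $3\gamma_1n/\eps+1$ of each color. Lemma \ref{targets}, applied to $T[A]$ with $d=0.99\delta^+$, gives a set $A_0\subseteq A$ with $|A_0|\ge1.28\delta^+$. Applied to $T[B]$ with all edges reversed, it gives a set $B_0\subseteq B$.

Each of Steps 2--6 has a \emph{mirror image}, obtained by reversing directions and exchanging $A,A_0,L^+$ with $B,B_0,L^-$. We perform it right after the step itself. Call a vertex $v\notin X$ \emph{fresh} for color $j$ if it meets fewer than $\gamma_3n$ colored edges, and meets no edge of color $j$ except possibly as an inner vertex of $P_j$. We maintain the following properties.
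\begin{enumerate}[(P1)]
\item The colored out-edges at each vertex of $L^+\cap A$ have distinct colors, and so do the colored in-edges at each vertex of $L^-\cap B$.
\item Each color $j$ has at most $\gamma_2n$ edges outside $P_j$.
\item Each vertex outside $X$ meets at most $\beta n/10$ colored edges.
\end{enumerate}
They hold now. By (P2), for each color all but at most $\gamma_3n$ vertices are fresh. The choices below preserve (P1) directly, and we verify (P2) and (P3) after Step 6.

\step{Step 2: out-edges of $X\cap L^+$.}
For each $x\in X\cap L^+$, color one further out-edge of $x$ in each color that is missing on its out-edges. This is possible by Step 1. None of these edges ends in $L^-$, so the mirror step uses different edges.

Next we remove all monochromatic cycles inside $X\cap L^+$. Consider such a cycle, of color $j$. It has an edge $xx'$ such that $x$ is the first vertex of at most $k/3$ of the paths. The vertex $x$ has exactly one out-edge of each color. Choose such an edge $xv$, of color $i$, so that
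\begin{itemize}
\item $x$ is not the first vertex of $P_i$, and $v\notin X$,
\item if $v\in L^-$, then $v$ has no in-edge of color $j$, and
\item $x'$ has no out-edge of color $i$ inside $X\cap L^+$.
\end{itemize}
These conditions exclude at most $k/3+2\gamma_2n<k$ colors. Exchange the colors of $xx'$ and $xv$. This destroys the cycle, creates no new monochromatic cycle inside $X\cap L^+$, and preserves (P1) and the paths. Repeat until no such cycle remains.

\step{Step 3: extending the paths.}
For each $j$, let $x$ be the first vertex of $P_j$. If the second vertex of $P_j$ is in $A_0$, call it $a_j$. Otherwise choose a fresh $a_j\in A_0$ such that $a_jx$ is an uncolored edge, and give this edge color $j$.

To see that this is possible, suppose that $x$ is the first vertex of $t$ paths of the second kind. Then $x$ has at most $1.1\delta^+-t$ outneighbors in $A_0$, so it has at least $t+0.1k$ inneighbors in $A_0$. No edge from $A_0$ to $x$ was colored before this step.

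The mirror step defines $b_j\in B_0$. Let $Q_j$ be the walk formed by $P_j$ and the edges just added to it. Since $A\cap L^-=B\cap L^+=A\cap B=\emptyset$, the vertex $a_j$ reaches $b_j$ along $Q_j$.

\step{Step 4: out-edges of $X\setminus L^+$.}
For each $x\in X\setminus L^+$ and each $j$ such that $x$ is not the tail of an edge of $Q_j$, give color $j$ to an uncolored edge from $x$ to a vertex that is fresh for $j$. This is possible because $d^+(x)>1.1k$, while $x$ has at most one colored edge of each color going to $V(T)\setminus X$.

\step{Step 5: edges leaving $A$.}
Color in turn all uncolored edges from $L^+\cap A$ to $V(T)\setminus A$. Each receives a color that appears on no edge at its tail and has been used fewer than $10\gamma_1n/\eps$ times in this step. There are at most $2\gamma_1n^2$ such edges, so at most $\beta n+k/5$ colors are excluded. None of these edges ends in $L^-$.

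\medskip
Fix a color $j$. Let $W_j$ be the set of vertices outside $X$ that meet an edge of color $j$ outside $P_j$, or are ends of $P_j$, or equal $a_j$ or $b_j$. Call $v\in W_j$ \emph{open} if $v\notin L^+$ or $v$ has no out-edge of color $j$. Every vertex of $X$ now meets color $j$. We claim that \emph{every vertex meeting color $j$ reaches an open vertex in color $j$.}

Observe that in Steps 3--5 and their mirror images, a vertex of $L^+\cap A$ that already meets color $j$ never receives an out-edge of color $j$. In particular the heads of the edges of color $j$ chosen in Step 4 are open. We check the claim in four cases.
\begin{itemize}
\item \emph{Vertices of $Q_j$.} The last vertex of $Q_j$ either lies in $B$ and is open, or lies in $X\setminus L^+$ and received an out-edge in Step 4.
\item \emph{Vertices outside $L^+$.} Such a vertex lies on $Q_j$, or is open, or received an out-edge in Step 4.
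\item \emph{Vertices of $X\cap L^+$.} By Step 2, following color $j$ leads out of $X\cap L^+$, to a vertex $v$. If $v\notin L^+$, we are done. Otherwise $v\in L^+\cap A$ has met color $j$ since Step 2. So $v$ is open, or its out-edge of color $j$ was first colored in Step 1 and has its head outside $L^+$.
\item \emph{Vertices of $L^+\cap A$.} Such a vertex is open, or its out-edge of color $j$ ends outside $L^+$, in $X$, or on $Q_j$.
\end{itemize}
This proves the claim. Its mirror image holds as well.

\step{Step 6: closing up.}
For each $j$, let $v_1,\dots,v_m$ be the open vertices and put $w_0=a_j$. For $i=1,\dots,m$, choose a fresh vertex $w_i\in A_0$. Give color $j$ to a path from $w_i$ to $w_{i-1}$, and then to a path from $v_i$ to $w_i$. Both paths consist of uncolored edges, have length at most $6$, and have fresh inner vertices in $A$. They exist by Lemma \ref{targets}; if $v_i\in B$, we begin with an uncolored edge from $v_i$ to a fresh vertex of $A$. Property (P1) is preserved because $v_i$ was open. No vertex of $L^-$ receives an in-edge, so the mirror step can be carried out in the same way.

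By the claim, every vertex that met color $j$ before this step now reaches $a_j$ and is reached from $b_j$. Also $a_j$ reaches $b_j$, and all new vertices lie on walks between old ones. So the edges of color $j$ form a strong subgraph $K_j$, which contains $X$, $a_j$ and $b_j$.

We now verify (P2) and (P3). After Step 5 each color has $O(\gamma_1n/\eps)$ edges outside $P_j$, and Step 6 adds at most $24|W_j|$ more. This gives (P2). For (P3), fix $v\notin X$. At most $2\gamma_1n$ edges at $v$ meet $X$, go from $A'$ to $B'$, or lie on some $P_j$. Apart from these, $v$ meets a bounded number of edges of any one color, and it acquires a new color only when it is chosen as a fresh vertex. So $v$ meets $O(\gamma_3n)$ colored edges.

\step{Step 7: attaching the other vertices.}
We apply Theorem \ref{edmonds} to the uncolored edges of $T[A]$, with $R_j=V(K_j)\cap A$. Let $S\subseteq A$ be nonempty.
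\begin{itemize}
\item Suppose that $S=\{v\}$. If $v\notin L^+$, then $v$ has at least $k$ uncolored out-edges in $T[A]$, by (P3). If $v\in L^+$, then all its edges leaving $A$ are colored. By (P1), it has at least $k-|\{j:v\in R_j\}|$ uncolored out-edges in $T[A]$.
\item If $2\le|S|\le k/4$, then each vertex of $S$ has at least $k/2$ uncolored edges to $A\setminus S$.
\item Suppose that $|S|>k/4$. For each $j$ with $a_j\notin S$ in turn, use Lemma \ref{targets} to find a path of at most five uncolored edges in $T[A]$ from $S$ to $a_j$, edge-disjoint from the earlier ones. Choose its first and inner vertices among those lying on fewer than $\sqrt n$ earlier paths, which excludes at most $6\sqrt n$ vertices. By (P3), each vertex equals $a_j$ for at most $\beta n/10$ colors, so the forbidden edges have maximum degree at most $\beta n$. Each path contains an edge leaving $S$, and $a_j\notin S$ whenever $R_j\cap S=\emptyset$.
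\end{itemize}
So the condition of Theorem \ref{edmonds} holds. We can therefore color edges inside $A$ so that every vertex of $A$ reaches $K_j$ in color $j$, for all $j$. Symmetrically, we color edges inside $B$ so that every vertex of $B$ is reached from $K_j$.

Finally, the uncolored edges from $B$ to $A$ form a bipartite graph of minimum degree at least $1.9k-\beta n\ge k$. By Theorem \ref{dewerra}, they can be colored so that every vertex of $A\cup B$ sees every color. Now in color $j$ each vertex of $A$ has an inneighbor in $B$, and so is reached from $K_j$. Each vertex of $B$ has an outneighbor in $A$, and so reaches $K_j$. Hence every color is strong and spanning.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be a $k$-edge-connected tournament on $n$ vertices, and put $\alpha=1/C$ with $C$ from Theorem \ref{sparse}. By that theorem we may assume that $k>\alpha n$. Let $\tau$ be given by Theorem \ref{robust}, put $\eps=\min\{\alpha,\tau\}$, let $\gamma$ be as in Proposition \ref{cut}, and put $\nu=\gamma^2/4$.

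If $T$ is a robust $(\nu,\tau)$-outexpander, we are done by Theorem \ref{robust}, since $\delta^0(T)\ge k$. Otherwise there is a set $S$ with $\tau n\le|S|\le(1-\tau)n$ such that $R=V(T)\setminus RN^+_\nu(S)$ satisfies $|S|+|R|>(1-\nu)n$. Since $e(S,R)\le\nu n^2$ and $T$ is a tournament, $|S\cap R|\le\sqrt{2\nu}\,n+1$. So at most $(\nu+\sqrt{2\nu})n+1$ vertices lie outside $S\cup R$, and
\[
e(S,V(T)\setminus S)\le2\sqrt\nu\,n^2=\gamma n^2 .
\]
Proposition \ref{cut}, with $A'=S$, completes the proof.
\end{proof}

\section{Concluding remarks}

We proved Conjecture \ref{conj} for all but finitely many tournaments. We have not proved it for tournaments on fewer than $n_0$ vertices, where it includes the cases of Kelly's conjecture not covered by \cite{KO}. Our value of $n_0$ comes from Theorem \ref{KO} and is very large. The proofs of Theorem \ref{sparse} and Proposition \ref{cut} do not use that theorem.

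It is natural to ask whether Theorem \ref{main} holds for all large semicomplete digraphs. By Theorems \ref{robust} and \ref{sparse}, only the analogue of Proposition \ref{cut} is missing. Our proof of that proposition uses the fact that both sides of a sparse cut in a $k$-edge-connected tournament have at least about $2k$ vertices. In a semicomplete digraph they may have only about $k$.

Finally, Bang-Jensen and Yeo \cite{BJY} also conjectured that every digraph of sufficiently large constant edge-connectivity has two edge-disjoint strong spanning subgraphs. Our arguments rely on density and do not address this problem.

\end{document}
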